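\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newenvironment{proof}{\noindent{\it Proof:}\ }{\hspace*{\fill}$\square$\bigskip}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Spontaneous polarization of the eight-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the formula that Baxter and Kelland conjectured in 1974 for the spontaneous polarization of the eight-vertex model, in the whole ordered regime. We also show that on every rhombus tiling of the plane with finitely many angles, the $Z$-invariant eight-vertex model has a Gibbs measure with this same polarization at each edge. Both proofs move the computation to a torus carrying additional train-tracks, whose angles are treated as complex variables. They use neither the Bethe ansatz nor any analyticity assumption. Finally, we deduce the continuously varying exponent of the polarization, Baxter's free energy, and the spectral gap of the XYZ chain.
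\end{abstract}

\section{Introduction}

In this paper we compute the {\bf spontaneous polarization} of the {\bf eight-vertex model}. To put the question in context, recall the two classical models that it contains, the Ising model and the six-vertex model. Their order parameters were found by Onsager and Yang \cite{Yang}, and by Baxter \cite{BaxF}, respectively. The eight-vertex model interpolates between the two, and is the standard example of a model whose critical exponents vary continuously. A formula for its polarization has been in the literature since 1974, but to our knowledge it has never been proved.

\medskip\noindent
The model is the following. Let $n$ be even. A {\bf configuration} puts an arrow on every edge of the $n\times n$ square torus, so that each vertex has an even number of incoming arrows. A vertex has weight $a$ if the incoming arrows come from the left and from below, or from the right and from above. It has weight $b$ for the other two adjacent pairs, $c$ for an opposite pair, and $d$ if it is a source or a sink. The probability of a configuration is proportional to the product of its weights, and we write $\langle\cdot\rangle_n$ for the expectation.

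The {\bf ordered regime} is $a,b>0$, $d\ge0$, $c>a+b+d$. Two configurations use only the weight $c$. Fix one of them, and let $\alpha_e$ be $1$ if the arrow on the edge $e$ agrees with it, and $-1$ otherwise. Following Baxter \cite[Chapter 10]{Book}, all weights in the ordered regime can be written as
\begin{equation}\label{weights}
a:b:c:d=s(x/z):s(z):s(x):p^{1/2}s(x)s(z)s(x/z),
\end{equation}
where $0<x<z<1$, $0\le p<x^2$, and
\[
s(z)=(z^{-1}-z)\prod_{k\ge1}\frac{(1-p^{2k}z^2)(1-p^{2k}z^{-2})}{(1-p^{2k-1}z^2)(1-p^{2k-1}z^{-2})}.
\]
Baxter and Kelland \cite{BK} conjectured that the polarization is
\begin{equation}\label{P0}
P_0=\prod_{k\ge1}\left(\frac{1+p^k}{1-p^k}\cdot\frac{1-x^{2k}}{1+x^{2k}}\right)^2 .
\end{equation}
Jimbo, Miwa and Nakayashiki \cite{JMN} recovered (\ref{P0}) from functional equations for a lattice with a broken rapidity line, and Lashkevich and Pugai \cite{LP} recovered it from a free field construction. Both derivations assume the existence and analytic properties of infinite-volume corner transfer matrices and vertex operators. Our main result, proved in Section \ref{sec4}, is the following.

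\begin{thm}\label{thm1}
For all weights in the ordered regime there are $K,\delta>0$ such that, for every even $n$ and any two vertical edges $e,f$ of the torus at vertical distance $m$,
\[
\big|\langle\alpha_e\alpha_f\rangle_n-P_0^2\big|\le Ke^{-\delta m}.
\]
\end{thm}

\begin{itemize}
\item When $p=x^4$ the model splits into two Ising models, and (\ref{P0}) is the square of the Onsager--Yang magnetization. When $p=0$ it is the six-vertex model, for which (\ref{P0}) was computed by the Bethe ansatz \cite{BaxF,IKMT}. We know of no earlier proof for any other value of $p$.
\item The recent probabilistic results on the ordered phase \cite{DGHMT,GP} and on the critical phase \cite{DKLM} concern the six-vertex model. They rely on percolation representations specific to that case. For $d>0$, renormalization gives the critical behavior of the energy near the Ising line \cite{Mas}. Theorem \ref{thm1} requires no small parameter and no correlation inequality.
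\item The companion formula of Barber and Baxter \cite{BB} for the spontaneous magnetization is not proved here.
\end{itemize}

\noindent
Our use of tori resembles the work of de Tili\`ere on dimers \cite{dT}, whose embedding of patches we adapt in Section \ref{sec5}. She computes local statistics on a rhombus tiling by adding train-tracks to a finite patch until it fits on a torus. Locality then guarantees that the added tracks do not affect the answer. For the eight-vertex model, locality is Baxter's $Z$-invariance \cite{BaxZ}, and Section \ref{sec3} gives it a quantitative form on tori. There we prove that the inversion relation of Stroganov and Baxter \cite{Str,Book} holds in operator norm. We then sort the eigenvalues of the transfer matrix by their zeros, as Kl\"umper and Zittartz did heuristically \cite{KZ}.

In Section \ref{sec4} we add to the torus one closed track with two bends, a finite version of the broken line of \cite{JMN}. The partition function is then a holomorphic function of the bending angle on an annulus. On one boundary circle the model is unitary when read from left to right, and on the other it is unitary when read from bottom to top. This determines the argument of the function on both circles, and hence the function.

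\medskip\noindent
In Section \ref{sec5} we consider an arbitrary rhombus tiling of the plane with finitely many angles. Arrows now cross the edges of the tiling, and an even number of them enter each rhombus. Fix $x$ and $p$. A rhombus entered through exactly two adjacent sides, meeting at an angle $\vartheta$, has the weight $b$ of (\ref{weights}) with $z=x^{\vartheta/\pi}$. The weights $c$ and $d$ are assigned as before, and are the same for $\vartheta$ and $\pi-\vartheta$. This is Baxter's {\bf $Z$-invariant model} \cite{BaxZ}.

A {\bf Gibbs measure} is a probability measure under which the conditional law of any finite set of arrows, given the others, is proportional to the product of the weights. Color the vertices of the tiling alternately black and white. Let $\alpha_e=1$ if the arrow across $e$ has the black endpoint on its left, and $\alpha_e=-1$ otherwise.

\begin{thm}\label{thm2}
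On every such tiling there is a Gibbs measure under which $\alpha_e$ has mean $P_0$ for every edge $e$.
\end{thm}

\noindent
That the polarization does not depend on the tiling was predicted in \cite{BaxZ}. Section \ref{sec6} gives the consequences for the critical exponent, the free energy and the XYZ chain.

\section{Features of the eight-vertex model}\label{sec2}

From now on $x$ and $p$ are fixed, and
\[
\nu=\max(x,p^{1/2}/x)<1,\qquad \A=\{z\in\C: x\le|z|\le1\}.
\]
The letters $K,\delta$ denote positive constants independent of $n$. We write $f\approx g$ when $f-g=O(e^{-\delta n})$, in operator norm unless otherwise stated. The trace norm is $\|\cdot\|_1$.

\subsection{Elliptic weights}

The function $s$ is a multiple of Jacobi's sn \cite[Chapter 15]{Book}. It is imaginary on the unit circle, positive and decreasing on $(p^{1/2},1)$, and satisfies
\[
s(1/z)=s(-z)=-s(z),\qquad s(x/z)s(xz)\big(1-p\,s(x)^2s(z)^2\big)=s(x)^2-s(z)^2 .
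\]
For $p>0$ it has degree two on $\C^*/p^{\mathbb Z}$, with poles $\pm p^{1/2}$, and
\begin{equation}\label{half}
s(p^{1/2}z)s(z)=-p^{-1/2}.
\end{equation}
Hence $s(x)^2-s(z)^2$ is positive on the unit circle, and has no zero or pole for $x<|z|<1/x$. Write its logarithm as $\sum_{k\in\mathbb Z}\rho_kz^k$, and set
\[
\kappa(z)=\exp\sum_{k\in\mathbb Z}\frac{\rho_k}{1+x^k}\,z^k,\qquad x^2<|z|<1/x .
\]
The coefficients $\rho_k=\rho_{-k}$ are real and vanish for odd $k$. So $\kappa(x/z)=\kappa(-z)=\kappa(z)$ and $\kappa(z)\kappa(1/z)=s(x)^2-s(z)^2$.

Let $a(z),\dots,d(z)$ be the four expressions in (\ref{weights}) divided by $\kappa(z)$. They are holomorphic for $x\nu<|z|<1/\nu$. In the basis $++,+-,-+,--$ of $\C^2\otimes\C^2$, define
\[
R(z)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix}.
\]
Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices and let $\sigma^0=1$. Subscripts indicate tensor factors, $t_j$ is transposition in the factor $j$, and $\tau$ exchanges two factors. The matrix $R$ commutes with $\tau$ and with $\sigma^1\otimes\sigma^1$. The identities above give
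\begin{align}
&R(1)=\tau,\qquad R(z)R(1/z)=1,\qquad R(z)^*=R(\bar z),\label{unit}\\
&R(x/z)=\sigma^1_1R(z)^{t_1}\sigma_1^1,\qquad R(-z)=-\sigma_2^3R(z)\sigma_2^3 .\label{cross}
\end{align}
In particular $R(z)$ is unitary when $|z|=1$. We also use the Yang--Baxter equation \cite[Chapter 10]{Book},
\begin{equation}\label{YB}
R_{12}(z)R_{13}(zw)R_{23}(w)=R_{23}(w)R_{13}(zw)R_{12}(z).
\end{equation}
Finally, $B=|{+-}\rangle+|{-+}\rangle$ is an eigenvector of $R(z)$, with eigenvalue $r(z)=b(z)+c(z)$.

\subsection{Train-tracks and transfer matrices}

We consider the model on any finite family of curves, called {\bf tracks}, which cross transversally. At each crossing, two opposite corners carry a parameter $z$ and the other two carry $x/z$. Two incoming arrows that bound a corner of parameter $z$ give the weight $a(z)$. For straight tracks, a corner of angle $\vartheta$ has parameter $x^{\vartheta/\pi}$. Drawing the tracks of a rhombus tiling perpendicular to its edges gives the $Z$-invariant model.

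Orient the tracks in any way, and record each arrow as $+$ or $-$ according to whether it follows the orientation. The weights at a crossing are then the entries of $R(z)$, where $z$ is the parameter of the corner between the two incoming half-tracks. We call it the {\bf parameter of the oriented crossing}. Reversing one of the two tracks replaces it by $x/z$.

A {\bf ring} is a cyclic sequence of sites $1,\dots,n$, each with a copy of $\C^2$ and a parameter $w_j$. It is {\bf unitary} if all $|w_j|=1$, and {\bf homogeneous} if all $w_j=1$. With an auxiliary factor $0$, set
\[
M(z)=R_{0n}(z/w_n)\cdots R_{01}(z/w_1),\qquad T(z)=\tr_0M(z),\qquad A(z)=\tr_0\big(\sigma_0^3M(z)\big).
\]
The {\bf transfer matrix} $T(z)$ describes a track crossing all the sites, and $A(z)$ records in addition one arrow on that track. The spin flip $X=\prod_j\sigma_j^1$ commutes with $T(z)$ and anticommutes with $A(z)$.

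By (\ref{YB}), the $T(z)$ commute with each other. Also by (\ref{YB}), if the site $i$ immediately precedes the site $j$, then $R_{ij}(w_i/w_j)$ intertwines $T(z)$ with the transfer matrix of the ring in which $i$ and $j$ are exchanged. We call this the {\bf exchange relation}.

For a unitary ring, (\ref{unit}) and (\ref{cross}) give
\[
M(xz)=\sigma_0^1\big(M(z)^{-1}\big)^{t_0}\sigma_0^1,\qquad M(z)^*=M(1/\bar z)^{-1}.
\]
Therefore
\begin{equation}\label{adj}
T(xz)=\tr_0M(z)^{-1},\qquad T(z)^*=T(x/\bar z),\qquad A(z)^*=-A(x/\bar z).
\end{equation}
On both boundary circles of $\A$, the four entries of $M(z)$ are entries of a unitary operator. By the maximum principle,
\begin{equation}\label{bounded}
\text{the entries of $M(z)$ have norm at most $1$ for all $z\in\A$.}
\end{equation}

\section{Ground states and locality}\label{sec3}

This section shows that on a unitary ring every track acts in the same way, whatever its parameter. Section \ref{sec31} gives the precise statement, Sections \ref{sec32} and \ref{sec33} prove it, and Section \ref{sec34} draws the consequence that we need.

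\subsection{Statement of result}\label{sec31}

For a unitary ring, the $T(z)$ and $X$ commute and form a family closed under adjoints. They therefore have a common orthonormal eigenbasis. The {\bf ground projector} $\Pi$ is the orthogonal projector onto the span of those eigenvectors whose eigenvalue $t(z)$ has no zero in $\A$.

\begin{proposition}\label{prop1}
The following hold for large $n$, uniformly over unitary rings.
\begin{enumerate}
\item If $n$ is odd, then $\Pi=0$. If $n$ is even, the range of $\Pi$ has dimension two, and $X$ has eigenvalues $1$ and $-1$ on it.
\item $T(z)\Pi\approx X\Pi$, uniformly for $z\in\A$. For the homogeneous ring, $T(1)\Pi=X\Pi$.
\item For $z$ in a fixed compact subset of the interior of $\A$, and $m\ge1$,
\[
\|T(z)^m(1-\Pi)\|\le e^{-\delta m},\qquad \|T(z)^m(1-\Pi)\|_1\le2(1+e^{-\delta m})^n-2 .
\]
\end{enumerate}
\end{proposition}

\noindent In particular, for such $z$,
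\begin{equation}\label{power}
T(z)^m\approx(X\Pi)^m\quad\text{in trace norm, when $m$ is of order $n$.}
\end{equation}

\subsection{Inversion relation}\label{sec32}

For $\xi,\eta\in\{0,1,2,3\}$, set
\[
\Lambda^{\xi\eta}(z)=\tfrac12\tr_0\big(\sigma_0^\xi M(z)\sigma_0^\eta M(z)^{-1}\big).
\]
These are the entries of the map $Y\mapsto MYM^{-1}$ on $2\times2$ matrices. For scalar matrices $N,N'$, the trace of $Y\mapsto NMYM^{-1}N'$ is $\tr_0(NM)\tr_0(M^{-1}N')$. Using (\ref{adj}), we get
\begin{align}
T(z)T(xz)&=1+\Lambda^{11}+\Lambda^{22}+\Lambda^{33},\label{inv1}\\
A(z)T(z)^*-T(z)A(z)^*&=2i(\Lambda^{12}-\Lambda^{21})\qquad\text{for }|z|=1.\label{inv2}
\end{align}

\begin{lem}\label{lem1}
There is $\theta<1$ such that, for every unitary ring, all $\xi,\eta\in\{1,2,3\}$ and $\nu^{1/4}\le|z|\le\nu^{-1/4}$,
\[
\|\Lambda^{\xi\xi}(z)\|\le\theta^n,\qquad\text{and}\qquad \|\Lambda^{\xi\eta}(z)\|\le K\theta^n\quad\text{if }p\ne x^4 .
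\]
The first bound holds on the same annulus, with the same $\theta$, for all parameters $(x,p)$ having a smaller value of $\nu$.
\end{lem}

\begin{proof}
Let $L(z)$ be the $4\times4$ matrix $(\Lambda^{\xi\eta})$ for a single site $j$ of parameter $1$. Let $\ell(z)$ be its block with indices in $\{1,2,3\}$. Since $L^{\xi0}=0$ for $\xi\ge1$, the corresponding block for the ring is the product
\[
\ell_n(z/w_n)\cdots\ell_1(z/w_1).
\]
Each factor is holomorphic for $\nu<|z|<1/\nu$. Moreover $\ell(1)=0$, since $R(1)=\tau$.

We claim that for $p\neq x^4$ there is a positive diagonal $3\times3$ matrix $G$ such that $\ell^*G\ell=G$ on one of the two circles $|z|=\nu^{\pm1/2}$.

Suppose first that $p<x^4$, so that $\nu=x$. We use fusion \cite{KRS}. Identify $Y$ with $\sum Y_{ik}|i\rangle\otimes\sigma^1|k\rangle\in\C^2\otimes\C^2$. The identity matrix becomes $B$, and by (\ref{cross}), $L(z)=R_{1j}(z)R_{2j}(xz)$. Let $G$ be $\tau R(1/x)$, computed with the weights (\ref{weights}) before division by $\kappa$. It is diagonal in the basis given by $\sigma^0,\dots,\sigma^3$. Its eigenvalue on $B$ is $0$, and the other three are
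\[
2s(x),\qquad s(x^2)\big(1\pm p^{1/2}s(x)^2\big).
\]
They are positive, because $x>p^{1/4}$ and, by (\ref{half}), $p^{1/2}s(p^{1/4})^2=1$ when $p>0$. Equation (\ref{YB}) gives $GL(z)=R_{1j}(xz)R_{2j}(z)G$. When $|z|^2=1/x$, (\ref{unit}) gives
\[
L(z)^*=R_{2j}(1/z)R_{1j}(1/(xz))=\big(R_{1j}(xz)R_{2j}(z)\big)^{-1}.
\]
So $L^*GL=G$, and the claim follows by restricting to the block.

Now suppose that $p>x^4$. Put $x'=p^{1/2}/x=\nu$, so that $p<x'^4$. By (\ref{half}), the weights with parameters $(x',p,1/z)$ are proportional to $(c,-d,a,-b)$. Thus the matrix $R'$ for $(x',p)$ satisfies
\[
R'_{0j}(1/z)\propto\sigma_j^2R_{0j}(z)\sigma_0^2,\qquad\text{so that}\qquad \ell'^{\,\xi\eta}(1/z)=\pm\sigma_j^2\ell^{\xi\eta}(z)\sigma_j^2,
\]
with a sign that depends only on $\eta$. The claim follows from the first case.

The product of the $\ell_j$ preserves $G$ on the same circle. Hence, on that circle,
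\[
\|\Lambda^{\xi\eta}\|\le(G_{\eta\eta}/G_{\xi\xi})^{1/2}.
\]
The bound also holds on the other circle, since $\Lambda^{\xi\eta}(z)^*=\Lambda^{\xi\eta}(1/\bar z)$. For $\xi=\eta$ it equals $1$, and so it extends to $p=x^4$ by continuity.

Let $g$ be the positive Green function of the annulus $\nu^{1/2}<|z|<\nu^{-1/2}$. Since the $j$-th factor vanishes at $w_j$, the function $\log\|\Lambda^{\xi\eta}(z)\|+\sum_jg(z,w_j)$ is subharmonic. The maximum principle gives the lemma, with $\theta$ the largest value of $e^{-g(z,w)}$ for $|w|=1$ and $\nu^{1/4}\le|z|\le\nu^{-1/4}$. For a smaller value of $\nu$, the bound $1$ holds on a larger annulus and hence on this one, so the same $\theta$ works.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}\label{sec33}

{\it Eigenvalues.} By (\ref{adj}), (\ref{inv1}) and Lemma \ref{lem1}, every eigenvalue satisfies $t(x/\bar z)=\overline{t(z)}$ and
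\[
t(z)t(xz)=1+O(\theta^n)\qquad\text{for }\nu^{1/4}\le|z|\le\nu^{-1/4}.
\]
So $|t|=1+O(\theta^n)$ on $\partial\A$, and the zeros of $t$ in $\A$ lie in a fixed compact subset of its interior. If $k$ is the winding number of $t$ on the unit circle, then the winding number on the inner circle is $-k$, and there are $2k$ zeros $\zeta$. With $g_\A$ the Green function of $\A$, the maximum principle gives
\begin{equation}\label{green}
\log|t(z)|=-\sum_\zeta g_\A(z,\zeta)+u(z),\qquad u\text{ harmonic},\quad u=O(\theta^n).
\end{equation}
Near the unit circle, $g_\A$ extends to an odd function under $z\mapsto1/\bar z$, and $|t(z)t(1/\bar z)|=1+O(\theta^n)$. The inner circle is symmetric. So (\ref{green}) holds on a fixed neighborhood of $\A$.

If $k\ge1$, we obtain $|t(z)|\le e^{-\delta k}$ on compact subsets of the interior. If $k=0$, we obtain $t'/t=O(\theta^n)$ on $\A$. Since $t(\sqrt x)$ is real, in this case $t\approx1$ or $t\approx-1$ uniformly on $\A$.

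\medskip\noindent
{\it Multiplicities.} Take $n$ so large that $3\theta^n<1$. The operator
\[
W=\frac1{2\pi i}\oint_{|z|=1}T(z)^{-1}T'(z)\,dz
\]
is self-adjoint. Its eigenvalues are the winding numbers, and $\Pi$ projects onto its kernel. Decrease $p$ to $0$, and then $x$ to $0$. Along this path $\nu$ does not increase, so $T$ stays invertible on the unit circle by Lemma \ref{lem1}. Thus $W$ varies continuously, and its multiplicities are constant.

For $p=0$ we have $s(x)^2-s(z)^2=x^{-2}(1-x^2z^2)(1-x^2z^{-2})$. So, near the unit circle, $x\kappa\to1$ and $(a,b,c,d)\to(z,0,1,0)$ as $x\to0$. In the limit, $T(z)$ is the cyclic shift times a factor $z/w_j$ for each pair of equal spins at the sites $j-1,j$. Hence $W$ counts the pairs of equal neighbors. The eigenvalue $k$ therefore has multiplicity $2\binom nk$ if $n-k$ is even, and does not occur otherwise. This proves point 3 and the dimensions in point 1.

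\medskip\noindent
{\it Signs.} Let $n$ be even. At the end of the path, the range of $\Pi$ is spanned by the two alternating states, and $X$ exchanges them. By continuity, this proves the rest of point 1.

For the homogeneous ring, $T(1)$ is the cyclic shift for all $x$ and $p$. The operator $XT(1)$ has finite order, and is the identity on the alternating states. By continuity it is the identity on the range of $\Pi$ along the whole path. For a general unitary ring, the eigenvalues of $XT(1)$ on the range of $\Pi$ are close to $\pm1$, and depend continuously on $(w_j)$. So they are all close to $1$, which proves point 2.\hspace*{\fill}$\square$

\subsection{Sliding tracks}\label{sec34}

Consider a unitary ring with an even number of sites. Suppose it consists of {\bf ordinary} sites $1,2,\dots$ of parameter $1$, and of a {\bf block} of one or two consecutive additional sites. Let $\Pi_j$ be the ground projector when the block lies between the ordinary sites $j$ and $j+1$.

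Let $S$ move the content of each ordinary site to the next one, so that $S\Pi_j=\Pi_{j+1}S$. Let $U_{j\to j'}$ be the product of the $R$-matrices that carry the block from position $j$ to position $j'$. It is unitary, and $U_{j\to j'}\Pi_j=\Pi_{j'}U_{j\to j'}$ by the exchange relation.

\begin{lem}\label{lem2}
If $j'-j$ is even and $|j'-j|\le n$, then $U_{j\to j'}\Pi_j\approx S^{j'-j}\Pi_j$.
\end{lem}

\begin{proof}
Put the block at position $j$. In $T(1)$, the factor of each ordinary site is $\tau$. So the auxiliary space takes the content of the site $j$, carries it across the block, and leaves it at the site $j+1$. Every other ordinary content also moves by one step. That is,
\[
T(1)=S\,U_{j\to j-1}.
\]
By Proposition \ref{prop1}, $U_{j\to j-1}\Pi_j\approx S^{-1}X\Pi_j$. Iterate this an even number of times, and take inverses for the other direction.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

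The proof uses Proposition \ref{prop2}, which is the subject of Section \ref{sec41}, and an elementary lemma on holomorphic functions, given in Section \ref{sec42}. They are combined in Section \ref{sec43}.

\subsection{A bent track on the torus}\label{sec41}

Let $n$ be even and large, and choose an even $h$ with $n/3\le h\le2n/3$. Take a torus with $n$ columns, oriented upwards, and $n-1$ rows, oriented to the right. All their crossings have parameter $\sqrt x$.

Add a closed track $\gamma$ as follows. It starts at a point $O$ just below row $1$, between columns $n$ and $1$. It climbs across rows $1,\dots,h$, turns right, and crosses columns $1,\dots,n$. It then descends across rows $h,\dots,1$, just to the left of its ascending part, and returns to $O$.

Mark a second point $O'$ on $\gamma$, between columns $h$ and $h+1$. Let $\gamma_1$ be the arc from $O$ to $O'$, and $\gamma_2$ the arc from $O'$ to $O$. Arrows pass unchanged through $O$ and $O'$. The oriented crossings have the following parameters:
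\[
\begin{array}{c|cc}
&\text{with a row}&\text{with a column}\\\hline
\gamma_1&w_1&\sqrt x/w_1\\
\gamma_2&w_2&\sqrt x\,w_2
\end{array}
\]
For $w_i=x^{\phi_i/\pi}$, these are the parameters of two straight segments making angles $\phi_1$ and $-\phi_2$ with the rows. Let $Z_n(w_1,w_2)$ be the partition function. It is holomorphic in a neighborhood of $\sqrt x\le|w_1|,|w_2|\le1$.

Write $\Pi(w)$ for the ground projector of the ring of $n$ sites with parameters $1,\dots,1,w$.

\begin{proposition}\label{prop2}
The following estimates hold uniformly.
\begin{enumerate}
\item If $|w_1|=|w_2|=1$, then $Z_n\approx\tr\big(\Pi(w_1)\Pi(1/w_2)\big)$, which is real.
\item If $|w_1|=|w_2|=\sqrt x$, then $\operatorname{Im}\big(r(x/(w_1w_2))\,Z_n\big)\approx0$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Read the torus from left to right. The ring consists of the $n-1$ rows and of $\gamma$. The parameter of $\gamma$ is $w_1$ along $\gamma_1$ and $1/w_2$ along $\gamma_2$. Both rings are unitary, and we distinguish them by the superscripts $+$ and $-$. With $T^\pm=T^\pm(\sqrt x)$ and $\gamma$ at position $h$,
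\[
Z_n=\tr\big(U^-_{h\to0}\,(T^-)^{n-h}\,(T^+)^h\,U^+_{0\to h}\big).
\]
By (\ref{power}) and Lemma \ref{lem2},
\[
Z_n\approx\tr\big(S^{-h}\,\Pi^-_h\Pi^+_h\,S^h\big)=\tr\big(\Pi(w_1)\Pi(1/w_2)\big).
\]

2. Read the torus from bottom to top, reversing the orientation of $\gamma_2$. Put $v_i=\sqrt x/w_i$, so that $|v_i|=1$. Rows $1,\dots,h$ act on the unitary ring made of the $n$ columns and of the block $(\gamma_2,\gamma_1)$, which has parameters $(1/v_2,v_1)$ and lies at position $n$. Call its transfer matrix $\widehat T$ and its ground projector $\widehat\Pi$. The other rows act on the homogeneous ring.

At $O$ and $O'$, the arrow points away from the bend on exactly one of the two arcs. So $O$ contributes the map $\iota:\psi\mapsto B\otimes\psi$, and $O'$ contributes $\iota^*$. Thus
\[
Z_n=\tr\big(T(\sqrt x)^{n-1-h}\,\iota^*\,V\,\widehat T(\sqrt x)^h\,\iota\big),
\]
where $V$ is the unitary operator
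\[
V=R_{h+1,\gamma_2}(v_2)\cdots R_{n\gamma_2}(v_2)\cdot R_{\gamma_1h}(v_1)\cdots R_{\gamma_11}(v_1).
\]
Since $R(1)=\tau$,
\[
\widehat T(v_1)=R_{\gamma_1\gamma_2}(v_1v_2)\,R_{\gamma_1n}(v_1)\cdots R_{\gamma_11}(v_1).
\]
The operator $U_{n\to h}$ is the product of the factors $R_{j\gamma_1}(1/v_1)R_{j\gamma_2}(v_2)$ for $j=h+1,\dots,n$, with $j=n$ acting first. By (\ref{YB}), $R_{\gamma_1\gamma_2}(v_1v_2)$ passes through each of these factors and reverses the order of its two terms. The crossings of $\gamma_1$ with the columns $n,\dots,h+1$ then cancel by (\ref{unit}). This gives
\[
U_{n\to h}\,\widehat T(v_1)=R_{\gamma_1\gamma_2}(v_1v_2)\,V .
\]
We have $\iota^*R_{\gamma_1\gamma_2}(z)=r(z)\iota^*$, and $\iota^*$ intertwines $S$ and $X$ on the two rings. Proposition \ref{prop1} and Lemma \ref{lem2} therefore give
\[
r(v_1v_2)\,\iota^*V\widehat\Pi\approx S^{h-n}X\,\iota^*\widehat\Pi .
\]
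On the homogeneous ring, $S\Pi=T(1)\Pi=X\Pi$. Since $h$ and $n-h$ are even, (\ref{power}) yields
\[
r(v_1v_2)\,Z_n\approx\tr\big(X\Pi\,S^{h-n}X\,\iota^*\widehat\Pi\,\iota\big)=\tr\big(\Pi\,\iota^*\widehat\Pi\,\iota\big).
\]
This is the trace of a product of two self-adjoint operators, so it is real.
\end{proof}

\subsection{Functions that are almost real on the boundary}\label{sec42}

\begin{lem}\label{lem3}
Let $f_n$ be holomorphic and bounded by $e^{Kn^2}$ on a fixed neighborhood of an annulus $q\le|w|\le1$, where $0<q<1$. If $\operatorname{Im}f_n\approx0$ uniformly on both boundary circles, then $f_n(w)\approx f_n(1)$ uniformly on the annulus.
\end{lem}

\begin{proof}
Write $f_n=\sum c_kw^k$. Taking Fourier coefficients on the two circles gives, uniformly in $k\ge1$,
\[
c_k\approx\bar c_{-k},\qquad c_kq^k\approx\bar c_{-k}q^{-k}.
\]
So $c_k\approx0$ and $c_{-k}q^{-k}\approx0$. Each non-constant term is therefore exponentially small on the annulus. By Cauchy's estimates, the terms with $|k|\ge K'n^2$ add up to $O(e^{-n})$ if $K'$ is large. Only $O(n^2)$ terms remain.
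\end{proof}

\subsection{Conclusion}\label{sec43}

On the homogeneous ring, with $n$ even, set $\Sigma=\Pi\sigma_n^3\Pi$. This operator is self-adjoint and anticommutes with $X$. By point 1 of Proposition \ref{prop1}, $\Sigma^2=P_n^2\,\Pi$ for some $P_n\ge0$. We first show that
\begin{equation}\label{Pn}
P_n\approx P_0 .
\end{equation}

On the unit circle, $s(x)+s(z)$ has positive real part. So $r=(s(x)+s(z))/\kappa$ has a holomorphic logarithm near that circle. Since $r(z)r(1/z)=1$, we can write
\[
\log r(z)=\sum_{k\ge1}r_k(z^k-z^{-k}),
\]
with $r_k$ real and exponentially decaying. Define
\[
F(\zeta)=\exp\Big(-2\sum_{k\ge1}r_k\,\frac{\zeta^k+\zeta^{-k}}{x^{-k}-x^k}\Big).
\]
This function is holomorphic and has no zero in a neighborhood of $\A$. It is real for $|\zeta|=1$. For $\zeta=xe^{-i\phi}$ its logarithm has imaginary part $-2\sum r_k\sin k\phi$, so $r(x/\zeta)F(\zeta)$ is real.

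By Proposition \ref{prop2}, Lemma \ref{lem3} applies to $f_n(w)=Z_n(iw,-iw)/F(w^2)$ on the annulus $\sqrt x\le|w|\le1$. Hence $f_n(i)\approx f_n(1)$. By (\ref{cross}), $\Pi(-1)=\sigma_n^3\Pi\sigma_n^3$. Point 1 of Proposition \ref{prop2} now gives
\[
Z_n(i,-i)\approx\tr\Pi(i)=2,\qquad Z_n(-1,1)\approx\tr\big(\sigma_n^3\Pi\sigma_n^3\Pi\big)=2P_n^2 .
\]
Therefore
\begin{equation}\label{ratio}
P_n^2\approx\frac{F(-1)}{F(1)}=\exp\Big(8\sum_{k\text{ odd}}\frac{r_kx^k}{1-x^{2k}}\Big).
\end{equation}

It remains to compute $r_k$ for odd $k$. Let $\Theta(y)=\prod_{m\ge0}(1-p^my)(1-p^{m+1}/y)$. Since $\kappa$ is even,
\[
\frac{r(z)}{r(-z)}=\frac{s(x)+s(z)}{s(x)-s(z)}=\frac{\Theta(xz)\,\Theta(-x/z)}{\Theta(-xz)\,\Theta(x/z)} .
\]
For $p=0$ the last equality is a direct factorization. For $p>0$, both sides are invariant under $z\mapsto pz$, have zeros $1/x,-x$ and poles $x,-1/x$, and equal $1$ at $z=1$. Now
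\[
\log\Theta(y)=-\sum_{k\ge1}\frac{y^k+p^ky^{-k}}{k(1-p^k)}\qquad\text{for }p<|y|<1,
\]
so that, for odd $k$,
\[
r_k=-\frac{x^k-p^kx^{-k}}{k(1-p^k)} .
\]
The exponent in (\ref{ratio}) is then
\[
-8\sum_{k\text{ odd}}\frac1k\Big(\frac{x^{2k}}{1-x^{2k}}-\frac{p^k}{1-p^k}\Big)
=4\sum_{m\ge1}\log\Big(\frac{1-x^{2m}}{1+x^{2m}}\cdot\frac{1+p^m}{1-p^m}\Big)=2\log P_0 .
\]
This proves (\ref{Pn}).

Finally, let $e$ and $f$ lie in the columns $n$ and $j$, at vertical distance $m$, where $1\le m\le n/2$. With $T=T(z)$,
\[
\langle\alpha_e\alpha_f\rangle_n=(-1)^{m+j}\,\frac{\tr(T^{n-m}\sigma_j^3T^m\sigma_n^3)}{\tr T^n}.
\]
By (\ref{power}), $\tr T^n\approx2$, and $T^{n-m}\approx(X\Pi)^{m}$ in trace norm. By Proposition \ref{prop1}, $\|T^m-(X\Pi)^m\|\le Ke^{-\delta m}$. Since $S\Pi=X\Pi$, we have $\Pi\sigma_j^3\Pi=(-1)^j\Sigma$. The numerator is thus
\[
(-1)^j\tr(X^m\Sigma X^m\Sigma)+O(e^{-\delta m})=(-1)^{m+j}\,2P_n^2+O(e^{-\delta m}).
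\]
Theorem \ref{thm1} follows from (\ref{Pn}). The case $m=0$ and bounded values of $n$ are absorbed in $K$.\hspace*{\fill}$\square$

\section{Gibbs measure on rhombus tilings}\label{sec5}

This section proves Theorem \ref{thm2}. Weak limits of Gibbs measures are Gibbs measures for the limiting weights, and $P_0$ is continuous in $p$. We may therefore assume that $p\ne x^4$.

\subsection{Polarization along a track}

\begin{lem}\label{lem4}
On the homogeneous ring with $n$ even, $\Pi A(z)\Pi\approx X\Sigma$ uniformly for $z\in\A$.
\end{lem}

\begin{proof}
Let $D(z)=X\Pi A(z)\Pi$. Since $A$ anticommutes with $X$, (\ref{adj}) gives $D(z)^*=D(x/\bar z)$.

Multiply (\ref{inv2}) by $\Pi$ on both sides. Lemma \ref{lem1} and Proposition \ref{prop1} show that $D\approx D^*$ on the unit circle. By the symmetry just noted, the same holds on the circle $|z|=x$.

Lemma \ref{lem3}, applied to $\langle\psi,D(z)\psi\rangle$ for unit vectors $\psi$, gives $D(z)\approx D(1)$. Finally $A(1)=S\sigma_n^3$, so $D(1)=\Sigma$.
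\end{proof}

\subsection{Embedding a patch in a torus}

We use two geometric facts.
\begin{itemize}
\item Every finite simply connected patch of a rhombus tiling of the plane can be completed, by finitely many rhombi, to a convex polygon \cite[Lemmas 4.2 and 4.3]{dT}.
\item A rhombus tiling of a convex polygon with no horizontal edge can be swept \cite{El}. That is, there is a sequence of upward edge-paths, going from the left boundary to the right boundary, in which consecutive paths differ by one rhombus.
\end{itemize}

Fix a patch, complete it to a polygon $Q$, and rotate $Q$ so that no edge is horizontal. Let $k$ be the number of its tracks, and orient them to the right. A track making the angle $\vartheta\in(0,\pi)$ with the upward vertical gets the parameter $z=x^{\vartheta/\pi}$ as a row. As a site of a vertical ring, it gets the parameter $w=\sqrt x/z$.

Sweeping $Q$ writes its partition function, with prescribed boundary arrows, as a product of matrices $\tau R(w/w')$. They act on $(\C^2)^{\otimes k}$, with the factors ordered from bottom to top.

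Take the $n\times n$ torus with $n$ even and all parameters $\sqrt x$, and remove $k$ consecutive rows. Insert $Q$ in their place, between columns $n$ and $1$. Continue each track of $Q$ on both sides, as a row with its own parameter. Between columns $n/2$ and $n/2+1$, join the two bunches of $k$ rows in order from bottom to top. All weights are nonnegative, and the resulting probability measure has the Gibbs property inside $Q$.

Fix an integer $l$. Between columns $n$ and $1$, choose edges $f_1,\dots,f_l$ on ordinary rows, at distances of order $n$ from $Q$ and from each other. Each sweeping path of $Q$ extends to a vertical cut of the torus through these edges. Along such a cut, $\alpha$ is $\sigma^3$ times an alternating sign, and we define $\alpha_{f_i}$ by this rule.

\begin{proposition}\label{prop3}
Let $e$ be an edge of $Q$, and let $I\subset\{e,f_1,\dots,f_l\}$. The mean of $\prod_{g\in I}\alpha_g$ is $0$ if $|I|$ is odd. If $|I|$ is even, it tends to $P_0^{|I|}$ as $n\to\infty$.
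\end{proposition}

\begin{proof}
The odd case follows by reversing all arrows, so let $|I|$ be even. Choose a sweeping path through $e$. Let $\mathbf w=(w_1,\dots,w_k)$ be the parameters along it, and let $\mathcal T$ be the transfer matrix of a column on the corresponding vertical ring.

By the exchange relation, the rhombi to the left of the path can be moved leftwards through the columns, and the others rightwards. They meet on the opposite side of the torus, where they form a matrix $J$ on $(\C^2)^{\otimes k}$. This matrix is independent of $n$ and commutes with $X$. It has nonnegative entries and positive diagonal entries. With $Y=\prod_{g\in I}\alpha_g$, the mean we want is
\[
\frac{H(Y,J)}{H(1,J)},\qquad\text{where}\quad H(Y,J)=\tr\big(Y\mathcal T^{n/2}J\mathcal T^{n/2}\big).
\]

Keep $J$ fixed, and let $\mathbf w$ vary in the domain $\sqrt x<|w_i|<1/\sqrt x$. Read the torus from bottom to top. The $k$ special rows and the marked rows give bounded operators, by (\ref{bounded}) applied to each half of the ring. The other rows give powers with bounded trace norm, by (\ref{power}). So $H(Y,J)$, $H(Y,1)$ and $H(1,J)$ are holomorphic in $\mathbf w$ and bounded uniformly in $n$. We claim that
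\begin{equation}\label{factor}
2H(Y,J)-H(Y,1)H(1,J)\longrightarrow0 .
\end{equation}
By Montel's theorem and the identity theorem, it suffices to prove this when all $|w_i|=1$.

In that case the vertical ring is unitary. Let $\Pi'$ be its ground projector. By (\ref{power}), $H(Y,J)\approx\tr(Y\Pi'J\Pi')$. Since $Y$ commutes with $X$, point 1 of Proposition \ref{prop1} gives
\[
\Pi'Y\Pi'=y_0\Pi'+y_1X\Pi',\qquad 2y_0\approx H(Y,1),\qquad 2y_1\approx\tr(Y\mathcal T^{n+1}).
\]
The last trace lives on a torus with $n+1$ columns. Read from bottom to top, it is exponentially small by (\ref{power}), because a ring of odd length has $\Pi=0$. So $H(Y,J)\approx y_0\tr(\Pi'J)\approx y_0H(1,J)$, which proves (\ref{factor}).

Return to the real values of $\mathbf w$, and compute $H(Y,1)$ from bottom to top. By (\ref{power}), each long stretch of ordinary rows projects onto the range of $\Pi$. On that range, up to exponentially small errors, an unmarked row acts as $X$ by Proposition \ref{prop1}, and a marked row acts as $X\Sigma$ by Lemma \ref{lem4}. Moving all factors $X$ to the left produces exactly the alternating signs in the definition of $\alpha$. Hence
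\[
H(Y,1)\approx2P_n^{|I|},\qquad H(1,1)\approx2 .
\]
Since all weights are nonnegative, $H(1,J)\ge\delta H(1,1)$. We may therefore divide (\ref{factor}) by $H(1,J)$, and conclude with (\ref{Pn}).
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Condition the measure on the torus on $\alpha_{f_1}=\dots=\alpha_{f_l}=1$. It still has the Gibbs property inside $Q$. Expand $\prod_i(1+\alpha_{f_i})$ and apply Proposition \ref{prop3}. As $n\to\infty$, the conditional mean of $\alpha_e$ tends, for every edge $e$ of $Q$, to
\[
P_0\,\frac{(1+P_0)^l-(1-P_0)^l}{(1+P_0)^l+(1-P_0)^l}.
\]
This tends to $P_0$ as $l\to\infty$. Passing to subsequences gives a measure on the patch which has the Gibbs property there, and under which every $\alpha_e$ has mean $P_0$. Let the patch increase to the whole tiling, and take a weak subsequential limit once more.\hspace*{\fill}$\square$

\section{Asymptotics and consequences}\label{sec6}

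Write $p=e^{-\varepsilon}$ and $x^2=p^{\mu/\pi}$, with $0<\mu<\pi$. The model becomes critical as $\varepsilon\to0$, and the distance to criticality is measured by $\Delta=e^{-2\pi^2/\varepsilon}$ \cite[Chapter 10]{Book}.

\begin{corollary}
For fixed $\mu$, as $\varepsilon\to0$, the polarization is equivalent to $\frac\pi\mu\,\Delta^{(\pi-\mu)/(4\mu)}$.
\end{corollary}

\begin{proof}
By Gauss's product formula and Poisson summation, with $q=e^{-\varepsilon}$,
\[
\prod_{k\ge1}\frac{1-q^k}{1+q^k}=\sum_{k\in\mathbb Z}(-1)^kq^{k^2}\sim2\sqrt{\pi/\varepsilon}\;e^{-\pi^2/(4\varepsilon)}.
\]
Apply this in (\ref{P0}) to $p$ and to $x^2$.
\end{proof}

\noindent
The next statement is Baxter's formula for the free energy \cite{Bax72}, with its first correction.

\begin{corollary}
For even $n$, the partition function of the $n\times n$ torus with the weights on the right of {\rm(\ref{weights})} is $\big(2+O(e^{-\delta n})\big)\kappa(z)^{n^2}$.
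\end{corollary}

\begin{proof}
It equals $\kappa(z)^{n^2}\tr T(z)^n$, and (\ref{power}) applies.
\end{proof}

\noindent
On the homogeneous ring, $\mathcal H_n=T(1)^{-1}T'(1)$ is the Hamiltonian of the XYZ chain in its N\'eel regime, up to an additive constant \cite[Chapter 10]{Book}.

\begin{corollary}
For large even $n$, two eigenvalues of $\mathcal H_n$ are $O(e^{-\delta n})$ and all the others are at least $\delta$. The span of the two lowest eigenvectors contains two orthogonal unit vectors in which $\sigma_j^3$ has mean $\pm(-1)^jP_0+O(e^{-\delta n})$.
\end{corollary}

\begin{proof}
The eigenvalue $t'(1)/t(1)$ is real, so it is the outward normal derivative of $\log|t|$ at $1$. In (\ref{green}), the function $u$ contributes $O(\theta^n)$ to this derivative. Each zero contributes at least a positive constant, since the zeros lie in a fixed compact subset of the interior of $\A$. This gives the first claim. For the second, take the two eigenvectors of $\Sigma$ in the range of $\Pi$, and use (\ref{Pn}).
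\end{proof}

\end{document}
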